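\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\atr}{\mathsf{ATR}_0}
\newcommand{\rca}{\mathsf{RCA}_0}
\newcommand{\fra}{\mathsf{FRA}}
\newcommand{\bi}{\mathsf{BI}}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathfrak M}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\lin}{\mathsf{lin}}
\newcommand{\args}{\mathsf{arg}}
\newcommand{\low}{\mathsf{low}}
\newcommand{\supp}{\mathsf{supp}}
\newcommand{\conc}{{}^\frown}

\title[Nash-Williams' Theorem for scattered orders]{On Nash-Williams' Theorem for scattered orders and the strength of Fraïssé's conjecture}
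\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Nash-Williams, the transfinite sequences with finite range over a well quasi-order are well quasi-ordered by embeddability. Pakhomov and Soldà proved this in $\atr$. The same question makes sense for labellings of other linear orders. For all countable linear orders and a single label, it is Fraïssé's conjecture.

We show that $\atr$ proves the finite range theorem for the orders built from points by finitely many rounds of well-ordered and reverse well-ordered sums, with no common bound on the number of rounds. This is optimal: if one further $\omega$-sum is allowed, the statement is unprovable in $\atr$, even without labels. In particular, Fraïssé's conjecture is not provable in $\atr$, which refutes a conjecture of Clote. In fact, it implies that every set belongs to a countable coded $\omega$-model of bar induction.
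\end{abstract}

\maketitle

\section{Introduction}

A quasi-order $Q$ is a \emph{well quasi-order} (wqo) if every sequence $(q_i)_{i\in\omega}$ in it is \emph{good}, that is, if $q_i\leq q_j$ for some $i<j$. Higman \cite{Hig} showed that the finite sequences over a wqo are wqo under embeddability. This fails for infinite sequences, but Nash-Williams \cite{NW} proved that it holds again if each sequence takes only finitely many values. The finiteness requirement can be traded for the stronger hypothesis that $Q$ is a \emph{better quasi-order} (bqo). A transfinite sequence is a labelled well-order, and Laver \cite{Lav} went on from well-orders to all countable linear orders. In particular he proved \emph{Fraïssé's conjecture} ($\fra$), which says that the countable linear orders are wqo under embeddability.

For well-orders, the logical strength of these results is known. By Shore \cite{Sho}, with a correction by Freund and Manca \cite{FM}, the statement that the countable well-orders are wqo implies $\atr$ over $\rca$. Pakhomov and Soldà proved in $\atr$ first the finite range theorem \cite{PS1}, and then the theorem that the transfinite sequences over a bqo form a bqo \cite{PS2}.

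Less is known about other linear orders. Marcone and Montalbán \cite{MM1} proved the restriction of $\fra$ to finite Hausdorff rank in a system well below $\atr$. Montalbán \cite{Mon2} proved $\fra$ in $\Pi^1_1\text{-}\mathsf{CA}_0$, and Freund \cite{Fre2} lowered this to a theory $\Pi^1_1\text{-}\mathsf{CA}_0^\Gamma$. Freund, Kowalik and Manca \cite{FKM} have recently characterized that theory by the well-ordering principle $Z\mapsto\psi(\Gamma_{\Omega+Z})$. As far as we know, the best lower bound has remained Shore's, and it has been conjectured since Clote \cite{Clo} that $\atr$ proves $\fra$ (see also \cite{Mar,Mon1}).

In this paper we determine how far the theorem of \cite{PS1} extends along the natural hierarchy of scattered orders. Let $\A_0$ consist of the one-point orders, and let $\A_{n+1}$ consist of the well-ordered and the reverse well-ordered sums of members of $\A_n$. Put $\A_{<\omega}=\bigcup_n\A_n$, and let $\A_\omega$ consist of the $\omega$-sums of members of $\A_{<\omega}$. We prove the following.
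\begin{itemize}
\item $\atr$ proves that, for every wqo $Q$, the $Q$-labelled members of $\A_{<\omega}$ with finite range are wqo. If $Q$ is bqo, the range may be arbitrary (Theorem \ref{thm:positive}).
\item $\atr$ does not prove that $\A_\omega$ is wqo, or that $\A_{<\omega}$ is bqo, even without labels. Each statement implies that every set belongs to a countable coded $\omega$-model of $\atr$ (Theorem \ref{thm:sharp}).
\item Over $\rca$, $\fra$ implies that every set belongs to a countable coded $\omega$-model of bar induction (Theorem \ref{thm:fra}).
\end{itemize}
The class $\A_1$ contains all non-empty well-orders, so the first item includes the main theorem of \cite{PS1}. The class $\A_{<\omega}$ also contains the orders of finite Hausdorff rank. For bqo labels and a fixed standard $n$, one can treat $\A_n$ by iterating \cite{PS2}; the difficulty in the first item is that $n$ may grow along the sequence. The other two items show that Clote's conjecture is false. We do not determine the exact strength of $\fra$: it lies between the third item and the upper bound of \cite{Fre2,FKM}.

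In Section \ref{sec:trees} we prove the first item for trees. A tree that does not embed a given one is cut into finitely many simpler layers, in the tradition of the computations of maximal order types begun in \cite{dJP}. The layers are then removed one at a time, while a Veblen function bounds the depth of the bad arrays that arise. Ranked fronts, the passage to children in a bad array, and the use of Ramsey's theorem to exploit finite range are taken from \cite{PS1}. Section \ref{sec:orders} transfers the result to linear orders by Laver's decomposition into indecomposables, in the form given by Montalbán's signed trees \cite{Mon1}.

The lower bounds rest on the construction of Section \ref{sec:coding}. We code an ordinal term by listing its subterms in increasing order and inserting an $\omega$-sum after each one. The index of a summand serves as a name for that subterm, and later subterms refer to their arguments only through these names. Given an embedding between two codes, we pick summands so far out that comparisons between names force comparisons between terms. Section \ref{sec:fra} applies this to the Bachmann--Howard notations.

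\section{Preliminaries}

\subsection{The theory $\atr$ and its $\omega$-models}\label{sec:models}

Our base theory is $\atr$, for which we refer to \cite{Sim}. All orders and trees are countable, and ordinals are elements of countable well-orders. We write $\oplus$ for the natural sum and $\varphi$ for the Veblen function. The following facts are provable in $\atr$.
\begin{enumerate}
\item Higman's Lemma: the finite sequences over a wqo are wqo \cite[Section X.3]{Sim}.
\item If $Z$ is a well-order, so are the notation systems $\varepsilon_Z$ and $\varphi_Z(0)$ \cite{MM2}.
\item Every set belongs to a countable coded $\omega$-model of $\Sigma^1_1\text{-}\mathsf{DC}_0$ \cite[Theorem VIII.4.20]{Sim}.
\end{enumerate}

Several of our inductions concern formulas with set quantifiers. In these cases we \emph{pass to a model}: we argue inside a model $\M$ as in (3) that contains the objects fixed so far. A formula relativized to $\M$ is arithmetical in the code of $\M$. Hence $\M$ satisfies induction for all formulas, along $\omega$ and along every well-order of the ambient universe that belongs to $\M$. By $\Sigma^1_1$ choice, $\M$ also admits arithmetical recursion along these well-orders, with the same results as in the ambient universe. True $\Pi^1_1$ statements hold in $\M$, and $\Sigma^1_1$ statements that hold in $\M$ are true.

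\subsection{Labelled orders and arrays}

Linear orders are assumed non-empty. We write $A\preceq B$ if $A$ embeds into $B$, and $A^*$ for the reverse of $A$. The product $A\cdot B$ is the sum of $B$ copies of $A$.

\begin{Definition}
A \emph{$Q$-labelled order} is a linear order $L$ with a map $\ell_L\colon L\to Q$. It has \emph{finite range} if $\ell_L$ does. For labelled orders, $L\preceq L'$ means that there is a strictly increasing $h\colon L\to L'$ with $\ell_L(x)\leq_Q\ell_{L'}(h(x))$ for all $x$.
\end{Definition}

In second-order arithmetic, a member of $\A_n$ is given together with its decomposition: the nested partitions into summands, and the direction of each index order. The same goes for $\A_\omega$, and a sequence of orders comes with a sequence of decompositions. For well-orders this is no additional information.

For an infinite $H\subseteq\omega$, let $[H]^{<\omega}$ and $[H]^\omega$ consist of its finite and its infinite subsets, viewed as increasing sequences. We put $X^-=X\setminus\{\min X\}$.

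\begin{Definition}
An \emph{array of depth $\leq\delta$ on $H$} is a function $f$ on $[H]^\omega$, given together with a set $S\subseteq[H]^{<\omega}$ and a map $\rho\colon S\to\delta$, such that:
\begin{itemize}
\item $S$ is closed under initial segments;
\item $\rho$ strictly decreases under proper extension;
\item $f(X)$ depends only on the shortest initial segment of $X$ outside $S$.
\end{itemize}
A \emph{restriction} of $f$ is its restriction to $[H']^\omega$, for an infinite $H'\subseteq H$. An array into a quasi-order is \emph{bad} if $f(X)\not\leq f(X^-)$ for all $X$. A quasi-order is \emph{bqo} if it has no bad array of any depth.
\end{Definition}

The values of an array may be numbers or sets. It is coded by $S$, $\rho$ and its values on the minimal sequences outside $S$, which form a ranked front when $S\neq\emptyset$. Thus conditions such as badness are arithmetical. We use three rules without comment.
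\begin{itemize}
\item Neither restriction nor the passage to $X\mapsto f(\{r\}\cup X)$ increases the depth.
\item An array computed pointwise from finitely many arrays of depth $\leq\delta$ has depth $\leq\delta$. (Take the union of the sets $S$ and the maximum of the maps $\rho$.)
\item If every $f_r$ has depth $\leq\delta$, then $X\mapsto f_{\min X}(X^-)$ has depth $\leq\delta+1$.
\end{itemize}

\subsection{Two tools: Clopen Ramsey's Theorem and splitting of products}

The lemmas of this subsection are standard. They hold inside any model $\M$, with ordinals taken from a true well-order that belongs to $\M$.

\begin{Lemma}\label{lem:ramsey}
Let $c$ be an array.
\begin{enumerate}
\item If $c$ has finitely many values, it has a constant restriction.
\item If for each $r$ it has finitely many values on the sets with minimum $r$, it has a restriction that depends only on $\min X$.
\end{enumerate}
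\end{Lemma}
\begin{proof}
We use induction on the depth; arrays of depth $0$ are constant. Otherwise each array $X\mapsto c(\{r\}\cup X)$ has smaller depth. By (1) for these arrays and dependent choice, we find infinite sets $H_0\supseteq H_1\supseteq\cdots$ with minima $r_0<r_1<\cdots$ such that $c(\{r_n\}\cup X)$ is constant for $X\in[H_{n+1}]^\omega$. The set $\{r_n:n\in\omega\}$ witnesses (2), and (1) follows by the pigeonhole principle.
\end{proof}

\begin{Lemma}\label{lem:split}
If $K\cdot L\preceq\sum_{b\in B}A_b$, then $L\preceq B$, or $K\preceq A_b$ for some $b$. Consequently, if $K^c\preceq A_1\cdots A_c$, then $K\preceq A_i$ for some $i$.
\end{Lemma}
\begin{proof}
Suppose that no copy of $K$ is mapped into a single summand. For $l\in L$, choose $b_l\in B$ such that the image of the $l$-th copy meets both $A_{b_l}$ and a later summand. Then $l\mapsto b_l$ is strictly increasing. The second assertion follows by induction on $c$.
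\end{proof}

Put $A^\#=A+A^2+A^3+\cdots$. For an $\varepsilon$-number $\varepsilon$, call $A$ \emph{$\varepsilon$-small} if $\xi\not\preceq A$ for some $\xi<\varepsilon$, and \emph{$\varepsilon^*$-small} if $\xi^*\not\preceq A$ for some $\xi<\varepsilon$. The ordinals below $\varepsilon$ and all reversed ordinals are $\varepsilon$-small. Dually, the reverses of the ordinals below $\varepsilon$ and all ordinals are $\varepsilon^*$-small.

\begin{Lemma}\label{lem:small}
The $\varepsilon$-small orders are closed under finite products and under $A\mapsto A^\#$. So are the $\varepsilon^*$-small orders.
\end{Lemma}
\begin{proof}
Let $\omega<\xi<\varepsilon$. By Lemma \ref{lem:split}, if $\xi$ embeds into none of $A_1,\dots,A_c$, then $\xi^c$ does not embed into their product. So if $\xi\not\preceq A$, then $\xi^\omega$ embeds into no $A^n$. Since $\xi\not\preceq\omega$, the same lemma gives $\xi^\omega\cdot\xi\not\preceq A^\#$. The argument for reverses is identical.
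\end{proof}

\section{Trees with finitely many alternations}\label{sec:trees}

\begin{Definition}
A \emph{$Q$-tree} is a well-founded tree in which every leaf has a \emph{label} in $Q$ and every inner node has a \emph{level} in $\omega$, which is at most the level of its parent. The \emph{sign} of an inner node is its level modulo $2$. For nodes $x,y$ of $Q$-trees, we define $x\leq y$ by recursion to hold in the following cases:
\begin{enumerate}
\item $x$ and $y$ are leaves, and the label of $x$ is $\leq_Q$ that of $y$;
\item $x\leq y'$ for some child $y'$ of $y$;
\item $x$ and $y$ are inner nodes of the same sign, and every child of $x$ is $\leq$ some child of $y$.
\end{enumerate}
\end{Definition}

An induction on the height shows that $\leq$ is a quasi-order. We identify a tree with its root, and we count a node among its own descendants.

Throughout this section we fix a sequence $(T_i)_{i\in\omega}$ of disjoint $Q$-trees, and ``node'' means a node of one of them. We assume:
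\begin{equation}\tag{$\dagger$}
\text{$Q$ is bqo, or $Q$ is wqo and each $T_i$ has finitely many labels.}
\end{equation}
Our aim is to show that the sequence is good. By arithmetical transfinite recursion, the relation $\leq$ exists and the heights of all nodes are below some ordinal $\gamma_0$. Let $\gamma>\gamma_0+1$ be a power of $\omega$, and let $\Theta=\varphi_\gamma(0)$. We pass to a model $\M$ containing all these objects. Until Proposition \ref{prop:trees} we argue in $\M$, and all depths are elements of $\Theta$.

\subsection{Cutting a tree into layers}

A set of nodes is \emph{closed} if it contains the children of its members. For a closed set $Y$, let $Y^+$ be the set of nodes all of whose children are in $Y$. It is closed and contains $Y$.

For a closed set $E$ and a sign $j$, we define $\rk^j_E(z)=0$ if $z$ is a leaf or $z\in E$. Otherwise, with $z'$ ranging over the children of $z$, we put
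\[
\rk^j_E(z)=\begin{cases}\bigl(\sup_{z'}\rk^j_E(z')\bigr)+1&\text{if $z$ has sign $j$,}\\ \sup_{z'}\rk^j_E(z')&\text{otherwise.}\end{cases}
\]
The superscript is always read modulo $2$. This rank is at most $\gamma_0$. It does not increase if we enlarge $E$ or replace $z$ by a descendant. By induction on $z$, if $\rk^j_E(z)\geq\rho+1$, then $z$ has an inner descendant $v\notin E$ of sign $j$ with $\sup_{v'}\rk^j_E(v')\geq\rho$.

Given a node $x$ and a closed set $E$, let $D(x,E)$ consist of the descendants of $x$ that are leaves or belong to $E$. We associate with $x$ and $E$ the closed sets
\begin{align*}
Y_0&=\{z: d\not\leq z\text{ for some }d\in D(x,E)\},\\
Y_{j+1}&=Y_j^+\cup\{z:\rk^j_{Y_j^+}(z)<\rk^j_E(x)\}.
\end{align*}

\begin{Lemma}\label{lem:layers}
If all levels in the tree of $x$ are $<N$ and $x\not\leq z$, then $z\in Y_N$.
\end{Lemma}
\begin{proof}
Write $D=D(x,E)$. We prove by induction on $j$ that, if $z\notin Y_j$, then $w\leq z$ for every descendant $w$ of $x$ that is in $D$ or has level $<j$. The lemma is the case $j=N$ and $w=x$. For $j=0$ the assertion is the definition of $Y_0$.

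Assume the assertion for $j$. Let $w\notin D$ be a descendant of $x$ of level $j$. We show by induction on $w$ that, for every $z$,
\[
\rk^j_{Y_j^+}(z)\geq\rk^j_E(w)\quad\text{implies}\quad w\leq z.
\]
Write $\rk^j_E(w)=\rho+1$. Choose an inner descendant $v\notin Y_j^+$ of $z$ of sign $j$ such that the ranks $\rk^j_{Y_j^+}(v')$ of its children have supremum $\geq\rho$. Let $w'$ be a child of $w$.
\begin{itemize}
\item Suppose that $w'$ is in $D$ or has level $<j$. As $v\notin Y_j^+$, some child $v'$ of $v$ is outside $Y_j$. Then $w'\leq v'$ by the assertion for $j$.
\item Otherwise $w'\notin D$ has level $j$, and $\rk^j_E(w')$ is a successor ordinal $\leq\rho$. So some child $v'$ of $v$ has $\rk^j_{Y_j^+}(v')\geq\rk^j_E(w')$. Then $w'\leq v'$ by the inner induction.
\end{itemize}
Hence $w\leq v\leq z$.

Now let $z\notin Y_{j+1}$. Then $z\notin Y_j$ and $\rk^j_{Y_j^+}(z)\geq\rk^j_E(x)\geq\rk^j_E(w)$ for all descendants $w$ of $x$. The assertion for $j+1$ follows.
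\end{proof}

\subsection{The complexity of an array}

Let $a$ be an array on $H$ whose values are ordinals $\leq\gamma_0$. Let $\lambda(a)$ be the least ordinal above all its values. If $\lambda(a)$ is a successor, put $p(a)=0$. If it is a limit, let $U(a)$ be the tree of those $\sigma\in[H]^{<\omega}$ such that the values $a(X)$, for $X$ extending $\sigma$, are cofinal in $\lambda(a)$. This is a subtree of the set $S$ attached to $a$, and we let $p(a)$ be the height of its root. In both cases $p(a)$ is at most the depth of $a$. We compare pairs of ordinals lexicographically.

\begin{Lemma}\label{lem:measure}
Let $a$ and $b$ be such arrays, on $H$ and on $H'\subseteq H$ respectively.
\begin{enumerate}
\item If $b(X)\leq a(X)$ for all $X\in[H']^\omega$, then $(\lambda(b),p(b))\leq(\lambda(a),p(a))$.
\item If $r\in H$, $r<\min H'$ and $b(X)<a(\{r\}\cup X)$ for all $X\in[H']^\omega$, then $(\lambda(b),p(b))<(\lambda(a),p(a))$.
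\end{enumerate}
\end{Lemma}
\begin{proof}
In both cases $\lambda(b)\leq\lambda(a)$, so suppose that equality holds. In (1), either both values of $p$ are $0$, or $U(b)\subseteq U(a)$. In (2) the common value cannot be a successor. The map $\sigma\mapsto\{r\}\cup\sigma$ then sends $U(b)$ into the part of $U(a)$ above $\{r\}$, so $p(b)<p(a)$.
\end{proof}

\begin{Definition}
An array $f$ is \emph{admissible} if it is bad and $f(X)$ is always a node of $T_{\min X}$. A \emph{refinement} of $f$ is an admissible array $g$, on a subset of the set on which $f$ is defined, such that $g(X)$ is always a descendant of $f(X)$.

Let $f$ be admissible, and let $E$ be an array of closed sets on the same set. Put $a_j(X)=\rk^j_{E(X)}(f(X))$. The \emph{complexity} of $(f,E)$ is the pair
\[
\bigl(\lambda(a_0)\oplus\lambda(a_1),\ p(a_0)\oplus p(a_1)\bigr)\in\gamma\times\Theta.
\]
\end{Definition}

\subsection{Removing the layers}

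The next lemma is the only place where $(\dagger)$ is used. It follows the corresponding steps of \cite{PS1}.

\begin{Lemma}\label{lem:step}
Let $f$ be admissible of depth $\leq\delta$.
\begin{enumerate}
\item $f$ has a restriction whose values are inner nodes of a single sign.
\item $f$ has a refinement $g$ of depth $\leq\delta+1$ such that $g(X)$ is always a child of $f(X)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
If (1) fails, Lemma \ref{lem:ramsey} gives a restriction whose values are leaves. Their labels form a bad array in $Q$. This is an array in the ambient universe too, because $\Theta$ is a well-order there, so $Q$ is not bqo. By $(\dagger)$ and Lemma \ref{lem:ramsey}(2), we can make the label depend only on $\min X$. This gives a bad sequence in the wqo $Q$, a contradiction.

For (2), restrict $f$ as in (1). Since $f(X)\not\leq f(X^-)$, some child of $f(X)$ is $\leq$ no child of $f(X^-)$. Let $g(X)$ be the first such child.
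\end{proof}

\begin{Lemma}\label{lem:key}
Let $(f,E)$ have complexity $(\Lambda,p)$, and let $f$ and $E$ have depth $<\varphi_\Lambda(\xi)$. Then $f$ has a refinement $g$ of depth $<\varphi_\Lambda(\xi+\omega^{p+1}+1)$ such that $g(X)\in E(X)$ for all $X$.
\end{Lemma}
\begin{proof}
We use induction on $(\Lambda,p)$, for all $f$, $E$ and $\xi\in\Theta$ at once. Put $\Delta=\varphi_\Lambda(\xi+\omega^{p+1})$, and call an array \emph{shallow} if its depth is $<\Delta$. Since $\Lambda\geq2$, the ordinal $\Delta$ is an $\varepsilon$-number. It is also a fixed point of $\varphi_{\Lambda'}$ for every $\Lambda'<\Lambda$. Suppose that $f$ has no refinement as required. We record two facts.

\smallskip\noindent
(A) \emph{Every shallow refinement $h$ of $f$ has a restriction on which $h(X)\notin E(X)$ for all $X$.}

This follows from Lemma \ref{lem:ramsey}(1) and our assumption.

\smallskip\noindent
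(B) \emph{If $h$ and $E'$ are shallow and $(h,E')$ has complexity $(\Lambda',p')<(\Lambda,p)$, then $h$ has a shallow refinement $h'$ with $h'(X)\in E'(X)$ for all $X$.}

Let $\delta<\Delta$ bound the two depths. If $\Lambda'=\Lambda$, choose $\xi'<\xi+\omega^{p+1}$ with $\delta<\varphi_\Lambda(\xi')$. As $p'<p$, we have $\xi'+\omega^{p'+1}+1<\xi+\omega^{p+1}$, so the induction hypothesis gives a shallow refinement. If $\Lambda'<\Lambda$, we have $p'\leq\delta\oplus\delta<\Delta$. The induction hypothesis, with $\delta+1$ in place of $\xi$, gives a refinement of depth below $\varphi_{\Lambda'}(\delta+1+\omega^{p'+1}+1)<\Delta$. This proves (B).

\smallskip\noindent
\emph{Claim. Let $h$ be a shallow refinement of $f$ on $K$, and let $r=\min K$. Then $h$ has a shallow refinement $h_0$ on a subset of $K\setminus\{r\}$ such that, for all $X$,}
\[
d\not\leq h_0(X)\quad\text{for some }d\in D\bigl(h(\{r\}\cup X),E(\{r\}\cup X)\bigr).
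\]

For $X\in[K\setminus\{r\}]^\omega$, let $Y_j(X)$ be the sets associated with $h(\{r\}\cup X)$ and $E(\{r\}\cup X)$. They form shallow arrays. Let $N$ exceed all levels in $T_r$. We construct successive shallow refinements $h_N,\dots,h_0$ of $h$ with $h_j(X)\in Y_j(X)$ for all $X$. The last one is as claimed. Since $h(\{r\}\cup X)\not\leq h(X)$, Lemma \ref{lem:layers} allows us to take for $h_N$ the restriction of $h$ to $K\setminus\{r\}$.

Given $h_{j+1}$, we first find a shallow refinement $h'$ of it with $h'(X)\in Y_j^+(X)$ for all $X$. If no restriction of $h_{j+1}$ will do, then by Lemma \ref{lem:ramsey} we may assume that $h_{j+1}(X)\notin Y_j^+(X)$ for all $X$. Put $E'(X)=E(X)\cup Y_j^+(X)$, and let $a_0,a_1$ be the rank arrays of $(f,E)$. From $h_{j+1}(X)\in Y_{j+1}(X)$ and the monotonicity of ranks, we get
\begin{align*}
\rk^j_{E'(X)}(h_{j+1}(X))&<\rk^j_{E(\{r\}\cup X)}\bigl(h(\{r\}\cup X)\bigr)\leq a_j(\{r\}\cup X),\\
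\rk^{j+1}_{E'(X)}(h_{j+1}(X))&\leq a_{j+1}(X),
\end{align*}
with the indices of $a$ read modulo $2$. By Lemma \ref{lem:measure}, the complexity of $(h_{j+1},E')$ is below $(\Lambda,p)$. Now (B), followed by (A), gives $h'$. Applying Lemma \ref{lem:step}(2) to $h'$, we obtain $h_j$. This proves the Claim.

\smallskip
Starting from $f_0=f$, use the Claim and dependent choice to obtain successive shallow refinements $f_n$ on sets $H_n$, with minima $r_0<r_1<\cdots$. Let $X$ be an infinite subset of $\{r_n:n\in\omega\}$ with $\min X=r_n$. Then $X\subseteq H_n$ and $X^-\subseteq H_{n+1}$. So we can let $g(X)$ be the first element of $D(f_n(X),E(X))$ with $g(X)\not\leq f_{n+1}(X^-)$.

The node $g(X^-)$ is a descendant of $f_m(X^-)$ for some $m>n$, and hence of $f_{n+1}(X^-)$. It follows that $g(X)\not\leq g(X^-)$. Thus $g$ is a refinement of $f$ of depth $\leq\Delta+1<\varphi_\Lambda(\xi+\omega^{p+1}+1)$. Each $g(X)$ is a leaf or belongs to $E(X)$, and by Lemma \ref{lem:step}(1) some restriction of $g$ has no leaves as values. This contradicts our assumption.
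\end{proof}

\begin{Proposition}\label{prop:trees}
$(\atr)$ Every sequence of $Q$-trees that satisfies $(\dagger)$ is good.
\end{Proposition}
\begin{proof}
Otherwise $X\mapsto T_{\min X}$ is an admissible array of depth $\leq1$ in $\M$. Lemma \ref{lem:key}, with $E(X)=\emptyset$, gives a contradiction.
\end{proof}

\begin{Remark}
It was essential that the number $N$ of layers depends on $r$ alone, and not on the rest of the set $\{r\}\cup X$. The bad array in the proof of Theorem \ref{thm:sharp} has a number of alternations that depends on the second element too.
\end{Remark}

\section{Labelled orders with finite range}\label{sec:orders}

To a node $x$ of a $Q$-tree we assign a labelled order $\lin(x)$. For a leaf, it is one point with the label of $x$. For an inner node, it is a sum of the orders $\lin(x')$ in which every child $x'$ occurs infinitely often. The sum has type $\omega$ if the sign is $0$, and type $\omega^*$ if it is $1$. Inside a model, an induction on the height of $y$ shows that
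\begin{equation}\label{eq:lin}
x\leq y\quad\text{implies}\quad\lin(x)\preceq\lin(y).
\end{equation}
A \emph{decomposition into trees} of a labelled order $L$ is a finite list $x_1,\dots,x_k$ of $Q$-trees, with labels from the range of $L$, such that $L$ and $\lin(x_1)+\dots+\lin(x_k)$ embed into each other.

\begin{Theorem}\label{thm:positive}
$(\atr)$ Let $(L_i)_{i\in\omega}$ be a sequence of $Q$-labelled members of $\A_{<\omega}$. Assume that $Q$ is wqo and each $L_i$ has finite range, or that $Q$ is bqo. Then $L_i\preceq L_j$ for some $i<j$.
\end{Theorem}
\begin{proof}
Let $\beta$ be a well-order longer than every index order in the given decompositions, where reverse well-orders are turned around. Pass to a model containing these data. The trees below come with rank functions into $\beta\cdot\omega$, so they are well-founded in the ambient universe. Each takes its labels from a single $L_i$. Hence Proposition \ref{prop:trees} applies to every sequence of them.

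We show by induction on $n$ that each summand $L\in\A_n$ occurring in the given decompositions has a decomposition into trees of height $\leq\beta\cdot n$, with all levels $<2n$. This is clear for $n=0$. For the step, let $L=\sum_{i\in I}K_i$ with $K_i\in\A_n$, and suppose that $I$ is well-ordered. We prove by induction on $\alpha\geq1$ that the sum over any interval of $I$ of type $\alpha$ has a decomposition into trees of height $\leq\beta\cdot n+\alpha$, with all levels $\leq2n$.

The case $\alpha=1$ is the outer induction hypothesis. For other successors we concatenate two lists. If $\alpha$ is a limit, cut the interval into $\omega$ consecutive intervals of smaller type, choose a list for each, and concatenate the lists into a sequence $(x_k)_{k\in\omega}$. Only finitely many $x_k$ are $\leq x_l$ for just finitely many $l$, since otherwise we could extract a bad subsequence. Let $k_0$ exceed all their indices. Form the tree $x$ whose root has level $2n$ and whose immediate subtrees are the $x_k$ with $k\geq k_0$. By \eqref{eq:lin} and the choice of $k_0$, the orders $\lin(x)$ and $\sum_{k\geq k_0}\lin(x_k)$ embed into each other. So $x_0,\dots,x_{k_0-1},x$ is the required list. If $I$ is reverse well-ordered, we argue symmetrically with roots of level $2n+1$.

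Now choose a list for each $L_i$. By Proposition \ref{prop:trees}, the trees in these lists form a wqo. By Higman's Lemma, for some $i<j$ the $i$-th list embeds into the $j$-th. Then $L_i\preceq L_j$ by \eqref{eq:lin}.
\end{proof}

By the reversal of \cite{Sho,FM}, the finite range statement of Theorem \ref{thm:positive} is equivalent to $\atr$ over $\rca$.

\section{Coding terms by linear orders}\label{sec:coding}

From now on, orders have no labels. The arguments in this section and the next start from a given embedding, and we tacitly pass to a model that contains it and the well-orders involved.

\subsection{The construction}

\begin{Definition}\label{def:coding}
A \emph{term order} is a linear order $T$ with a length function $T\to\omega$ and finite sets $\args(t)\subseteq T$, such that each $a\in\args(t)$ is both smaller and shorter than $t$.

A \emph{coding} of $T$ assigns a linear order $M(t,\nu)\not\preceq\omega$ to each $t\in T$ and each $\nu\colon\args(t)\to\omega$, in such a way that $s\leq t$ holds whenever
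\begin{enumerate}
\item $M(s,\nu)\preceq\omega\cdot M(t,\mu)^N$ for some $N$, and
\item $\nu(a)\leq\mu(b)$ implies $a\leq b$, for all $a\in\args(s)$ and $b\in\args(t)$.
\end{enumerate}
\end{Definition}

Fix a coding. For $s\in T$, let $s_1<\dots<s_k=s$ list the closure of $\{s\}$ under $\args$, and put $\|s\|=k$. Note that $\args(s_{i+1})\subseteq\{s_1,\dots,s_i\}$. For a sequence $\vec n=(n_1,\dots,n_i)$ with $i<k$, write $M_s(\vec n)=M(s_{i+1},\nu)$, where $\nu(s_p)=n_p$. For $N\geq1$, define orders $L^N_s(\vec n)$ by downward recursion on the length of $\vec n$. If the length is $k$, then $L^N_s(\vec n)$ is a point. If it is smaller, then
\[
L^N_s(\vec n)=\Bigl(\sum_{n<\omega}L^N_s(\vec n\conc n)\Bigr)\cdot M_s(\vec n)^N.
\]
Finally, put $L^N_s=L^N_s(\emptyset)$ and $L_s=L^1_s+L^2_s+\cdots$.

\begin{Proposition}\label{prop:coding}
$(\atr)$ Let $s,t\in T$.
\begin{enumerate}
\item If $N>\|t\|$ and $L^N_s\preceq L^{N'}_t$ for some $N'$, then $s\leq t$.
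\item If $L_s\preceq L_t$, then $s\leq t$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Let $s_1<\dots<s_k$ and $t_1<\dots<t_l$ be the two lists. We begin with an observation.

\smallskip\noindent
\emph{Claim. Let $M\not\preceq\omega$ and $K\cdot M^c\preceq L^{N'}_t(\vec m)$, where $c>l-|\vec m|$. Then $\vec m$ has an extension $\vec m'$, possibly $\vec m$ itself, of length $<l$ such that}
\[
K\preceq L^{N'}_t(\vec m')\quad\text{and}\quad M\preceq\omega\cdot M_t(\vec m')^{N'}.
\]

We use induction on $l-|\vec m|$. The case $|\vec m|=l$ is impossible, as $M$ is infinite. Otherwise $L^{N'}_t(\vec m)$ is a sum of orders of the form $L^{N'}_t(\vec m\conc m)$, indexed by $\omega\cdot M_t(\vec m)^{N'}$. Apply Lemma \ref{lem:split} to $(K\cdot M^{c-1})\cdot M$. If $M$ embeds into the index order, take $\vec m'=\vec m$. If not, then $K\cdot M^{c-1}\preceq L^{N'}_t(\vec m\conc m)$ for some $m$, and the induction hypothesis applies.

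\smallskip
To prove (1), we construct numbers $n_1,\dots,n_k$ and sequences $\emptyset=\vec m^0,\vec m^1,\dots,\vec m^k$, each extending the previous one. The length $j_i$ of $\vec m^i$ will be $<l$, and for $1\leq i\leq k$ we will have:
\begin{enumerate}
\item[(a)] $L^N_s(n_1,\dots,n_i)\preceq L^{N'}_t(\vec m^i)$;
\item[(b)] $n_i$ is larger than all entries of $\vec m^i$;
\item[(c)] $s_i\leq t_{j_i+1}$.
\end{enumerate}
For $i=0$, condition (a) is the hypothesis. At step $i$, put $\vec n=(n_1,\dots,n_{i-1})$. Apply the Claim to the embedding given by (a) for $i-1$, with $K=\sum_n L^N_s(\vec n\conc n)$, $M=M_s(\vec n)$ and $c=N$. We get an extension $\vec m^i=(m_1,\dots,m_{j_i})$ of $\vec m^{i-1}$ with
\[
K\preceq L^{N'}_t(\vec m^i)\quad\text{and}\quad M_s(\vec n)\preceq\omega\cdot M_t(\vec m^i)^{N'}.
\]
Choose $n_i$ as in (b). Then (a) holds, since $L^N_s(\vec n\conc n_i)$ is a summand of $K$.

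The second embedding is condition (1) of Definition \ref{def:coding} for the terms $s_i$ and $t_{j_i+1}$. To check condition (2), suppose that $n_p\leq m_q$, where $p<i$ and $q\leq j_i$. By (b) for $p$, the entry $m_q$ does not belong to the initial segment $\vec m^p$, so $q>j_p$. By (c) for $p$, we get $s_p\leq t_{j_p+1}\leq t_q$, as required. Hence (c) holds for $i$. At the end we have $s=s_k\leq t_{j_k+1}\leq t$.

For (2), take $N=l+1$. By induction, $L^N_s(\vec n)\preceq L^{N+1}_s(\vec n)$ for all $\vec n$. Therefore
\[
L^N_s\cdot M_s(\emptyset)\preceq L^{N+1}_s\preceq L_t=\sum_{N'}L^{N'}_t.
\]
Since $M_s(\emptyset)\not\preceq\omega$, Lemma \ref{lem:split} gives $L^N_s\preceq L^{N'}_t$ for some $N'$, and (1) applies.
\end{proof}

\subsection{One more sum}

For a linear order $Z$, let $\Gamma_Z$ be the usual notation system \cite{Rat}, in the form of \cite[Section 2]{FKM}. Each term $t$ has exactly one of the following forms:
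\begin{itemize}
\item $0$;
\item a constant $\Gamma_u$ with $u\in Z$, these being ordered like $Z$;
\item a sum $a+b$, where $a$ is the first summand and $b$ is the rest;
\item $\overline\varphi_a(b)$.
\end{itemize}
In the last two cases $a,b<t$, and we put $\args(t)=\{a,b\}$. Otherwise $\args(t)=\emptyset$. Both binary operations are weakly monotone in each argument; this is the property behind Friedman's lower bound for Kruskal's theorem \cite{Sim85}. Rathjen \cite[Theorem 1.4]{Rat} showed that, over $\rca$, the order $\Gamma_Z$ is well-ordered for every well-order $Z$ if and only if every set belongs to a countable coded $\omega$-model of $\atr$.

\begin{Theorem}\label{thm:sharp}
$(\atr)$ Suppose that $\A_\omega$ is wqo, or that $\A_{<\omega}$ is bqo. Then every set belongs to a countable coded $\omega$-model of $\atr$.
\end{Theorem}
\begin{proof}
Let $Z$ be a well-order. For $t\in\Gamma_Z$, put $M(t,\nu)=\varepsilon_\xi\cdot\varepsilon_\eta^*$, where $\xi,\eta\in\omega\cdot2+Z$ are given by
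\[
(\xi,\eta)=\begin{cases}
(0,\,0)&\text{if }t=0,\\
(\omega\cdot2+u,\,0)&\text{if }t=\Gamma_u,\\
(\omega+\nu(a),\,1+\nu(b))&\text{if }t=a+b,\\
(\nu(a),\,\omega+\nu(b))&\text{if }t=\overline\varphi_a(b).
\end{cases}
\]
We check that this is a coding. Assume conditions (1) and (2) of Definition \ref{def:coding}, with $s\neq0$. By Lemma \ref{lem:small},
\[
\varepsilon_\xi\cdot\varepsilon_\eta^*\preceq\omega\cdot(\varepsilon_{\xi'}\cdot\varepsilon_{\eta'}^*)^N\quad\text{implies}\quad\xi\leq\xi'\text{ and }\eta\leq\eta'.
\]
Inspecting the four cases, we see that $t$ has the same form as $s$. If they are constants, then $s\leq t$ at once. Otherwise let $a,b$ and $c,d$ be their arguments. We have $\nu(a)\leq\mu(c)$ and $\nu(b)\leq\mu(d)$, so $a\leq c$ and $b\leq d$ by condition (2). Hence $s\leq t$.

By construction, $L^N_t\in\A_{(2N+1)\|t\|}$, and so $L_t\in\A_\omega$. Suppose that $t^0>t^1>\cdots$ is a descending sequence in $\Gamma_Z$. By Proposition \ref{prop:coding}(2), $(L_{t^i})_{i\in\omega}$ is a bad sequence in $\A_\omega$. By Proposition \ref{prop:coding}(1), the map that sends $\{i<j<\cdots\}$ to $L_{t^i}^{\|t^j\|+1}$ is a bad array in $\A_{<\omega}$. So under either hypothesis $\Gamma_Z$ is well-ordered, and Rathjen's theorem applies.
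\end{proof}

By Gödel's second incompleteness theorem, neither hypothesis is provable in $\atr$. Thus Theorem \ref{thm:positive} cannot be extended to $\A_\omega$, and its conclusion cannot be strengthened from wqo to bqo.

\section{Fraïssé's conjecture and bar induction}\label{sec:fra}

With all countable linear orders available, we can code a much stronger notation system. We first represent hereditarily finite sets by orders, and then terms by such sets.

\subsection{Hereditarily finite sets}

Let $W$ be a well-order. We take urelements $\mathsf p_n$ for $n\in\omega$ and $\mathsf r_w$ for $w\in W$. They form two incomparable chains, ordered by their indices. Consider the urelements together with the hereditarily finite, hereditarily non-empty sets built from them. Let $\supp(x)$ be the set of urelements that occur in $x$. We define $x\lesssim y$ by recursion to mean:
\begin{enumerate}
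\item every element of $\supp(x)$ is $\leq$ some element of $\supp(y)$, and
\item if $x$ and $y$ are both sets, every member of $x$ is $\lesssim$ some member of $y$.
\end{enumerate}
This is the order used in \cite{Fre1} and denoted by $\lesssim^*$ in \cite{PS1}.

Put $[\mathsf p_n]=\varepsilon_n$ and $[\mathsf r_w]=\varepsilon_w^*$. For a set $x$, let $A_x$ be the product of the orders $[x']$ for $x'\in x$, in some fixed order, and put $[x]=A_x^\#$. No $[x]$ or $A_x$ embeds into $\omega$.

\begin{Lemma}\label{lem:hf}
$(\atr)$ Suppose that $[x]$ embeds into a finite product in which every factor is $\omega$ or $[y]$ with $y\in Y$. Then $x\lesssim y$ for some $y\in Y$.
\end{Lemma}
\begin{proof}
We use induction on $x$. Let $x=\mathsf p_n$. If no $\supp(y)$ with $y\in Y$ contains a $\mathsf p_m$ with $m\geq n$, then the product is $\varepsilon_n$-small by Lemma \ref{lem:small}, so it does not embed $\varepsilon_n$. The case $x=\mathsf r_w$ is dual.

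Now let $x$ be a set, and let the product have $c$ factors. As $(A_x^2)^c\preceq[x]$, Lemma \ref{lem:split} shows that $A_x^2$ embeds into one of the factors. This factor is not $\omega$, so it is some $[y]$. For $u\in\supp(x)$ we have $[u]\preceq A_x\preceq[y]$, and clause (1) for $x\lesssim y$ follows from the case of urelements. If $y$ is a set, then $A_x\cdot A_x\preceq\sum_nA_y^n$, so $A_x\preceq A_y^n$ for some $n$ by Lemma \ref{lem:split}. Thus, for each $x'\in x$, the order $[x']$ embeds into a product of orders $[y']$ with $y'\in y$. Clause (2) follows from the induction hypothesis.
\end{proof}

\subsection{The Bachmann--Howard notations}

Fix a well-order $Z$. We recall the linear order $\vartheta_Z$ of Rathjen and Valencia Vizcaíno \cite[Section 2]{RV}. Its terms are $0$, the \emph{atoms} and the \emph{composite} terms. The atoms denote $\varepsilon$-numbers. They are $\vartheta\alpha$ for any term $\alpha$, then $\Omega$, and then $\mathfrak E_u$ for $u\in Z$, with $\vartheta\alpha<\Omega<\mathfrak E_u$ and with the $\mathfrak E_u$ ordered like $Z$. A composite term is a Cantor normal form
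\[
\alpha=\omega^{\alpha_0}+\dots+\omega^{\alpha_{k-1}},\qquad\alpha>\alpha_0\geq\dots\geq\alpha_{k-1}.
\]
Composite terms are compared lexicographically, and a composite $\alpha$ is below an atom if and only if $\alpha_0$ is. Let $\kappa(\alpha)$ be the largest atom below $\Omega$ in the hereditary Cantor normal form of $\alpha$, or $0$ if there is none. Then
\begin{equation}\label{eq:theta}
\kappa(\alpha)<\vartheta\alpha,\qquad\text{and}\qquad\alpha<\beta\ \wedge\ \kappa(\alpha)<\vartheta\beta\ \Rightarrow\ \vartheta\alpha<\vartheta\beta.
\end{equation}
Let $\bi$ be $\mathsf{ACA}_0$ with transfinite induction for all formulas along all well-founded relations. The Main Theorem of \cite{RV} states that, over $\rca$, the order $\vartheta_Z$ is well-ordered for every well-order $Z$ if and only if every set belongs to a countable coded $\omega$-model of $\bi$.

For $\alpha\geq\Omega$, define $\pi(\alpha)\in(1+Z)\times\omega$ as follows. Put $\pi(\Omega)=(0,0)$ and $\pi(\mathfrak E_u)=(1+u,0)$. If $\alpha$ is composite, add $1$ to the second coordinate of $\pi(\alpha_0)$. The first coordinate of $\pi(\alpha)$ names the largest atom $\leq\alpha$, and the second counts the exponentiations above it. For the lexicographic order, $\pi$ is weakly monotone, and $\pi(\alpha_j)<\pi(\alpha)$ for every exponent $\alpha_j\geq\Omega$.

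Define a finite set $\low(\alpha)$ of terms below $\Omega$. It is $\{\alpha\}$ if $\alpha<\Omega$, it is empty if $\alpha\geq\Omega$ is an atom, and it is $\bigcup_j\low(\alpha_j)$ if $\alpha>\Omega$ is composite. Take $W=((1+Z)\times\omega)\times\omega$, ordered lexicographically. For $\nu\colon\low(\alpha)\to\omega$, put
\[
e_\nu(\alpha)=\begin{cases}
\mathsf p_{\nu(\alpha)+1}&\text{if }\alpha<\Omega,\\
\{\mathsf p_0,\ \mathsf r_{(\pi(\alpha),0)}\}&\text{if $\alpha\geq\Omega$ is an atom},\\
\bigl\{\{\mathsf r_{(\pi(\alpha),j)},\ e_\nu(\alpha_j)\}:j<k\bigr\}&\text{if $\alpha>\Omega$ is composite}.
\end{cases}
\]
This way of coding Cantor normal forms by tagged finite sets is adapted from Freund \cite{Fre1}. What matters for us is that the tags do not depend on $\nu$.

\begin{Lemma}\label{lem:cnf}
$(\atr)$ Suppose that $e_\nu(\alpha)\lesssim e_\mu(\beta)$, and that $\nu(a)\leq\mu(b)$ implies $a\leq b$ for all $a\in\low(\alpha)$ and $b\in\low(\beta)$. Then:
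\begin{enumerate}
\item every $a\in\low(\alpha)$ is $\leq$ some $b\in\low(\beta)$;
\item $\alpha\leq\beta$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The urelement $\mathsf p_{\nu(a)+1}$ is below an element of $\supp(e_\mu(\beta))$. That element is not $\mathsf p_0$, so it has the form $\mathsf p_{\mu(b)+1}$. This proves (1).

We prove (2) by induction on the length of $\alpha$. For $\alpha<\Omega$ it follows from (1). Let $\alpha\geq\Omega$. Comparing the urelements $\mathsf r_w$ in the two supports, we get $\beta\geq\Omega$ and $\pi(\alpha)\leq\pi(\beta)$. If the last inequality is strict, then $\alpha<\beta$. Otherwise $\alpha$ and $\beta$ are the same atom, or both are composite. In the latter case, write $\pi$ for the common value. For each $j<k$ there is $j'$ with
\[
\{\mathsf r_{(\pi,j)},\ e_\nu(\alpha_j)\}\lesssim\{\mathsf r_{(\pi,j')},\ e_\mu(\beta_{j'})\}.
\]
All $\mathsf r_w$ in $\supp(e_\mu(\beta_{j'}))$ have $w<(\pi,0)$, so $j\leq j'$. The support of $e_\nu(\alpha_j)$ contains some $\mathsf p_n$, so $e_\nu(\alpha_j)\not\lesssim\mathsf r_{(\pi,j')}$. Hence $e_\nu(\alpha_j)\lesssim e_\mu(\beta_{j'})$, and the induction hypothesis gives $\alpha_j\leq\beta_{j'}\leq\beta_j$. As this holds for all $j<k$, we get $\alpha\leq\beta$.
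\end{proof}

\begin{Theorem}\label{thm:fra}
$(\rca)$ $\fra$ implies that every set belongs to a countable coded $\omega$-model of $\bi$.
\end{Theorem}
\begin{proof}
By \cite{Sho,FM} we may argue in $\atr$. Let $Z$ be a well-order, and let $T$ consist of the terms of $\vartheta_Z$ below $\Omega$. For $t\in T$, let $t^\circ$ be the normal form of $\Omega+\Omega+\alpha$ if $t=\vartheta\alpha$, and of $\Omega+t$ if $t$ is not an atom. Put
\[
\args(t)=\low(t^\circ),\qquad M(t,\nu)=[e_\nu(t^\circ)].
\]
If $t$ is not an atom, $\args(t)$ is the set of its exponents. If $t=\vartheta\alpha$, the members of $\args(t)$ are subterms of $\alpha$ built from atoms $\leq\kappa(\alpha)$, so they are below $t$ by \eqref{eq:theta}. Moreover, if $\kappa(\alpha)\neq0$, then $\kappa(\alpha)$ is $\leq$ one of them. In particular $T$ is a term order.

To see that $M$ is a coding, assume conditions (1) and (2) of Definition \ref{def:coding}. Lemma \ref{lem:hf} gives $e_\nu(s^\circ)\lesssim e_\mu(t^\circ)$. By Lemma \ref{lem:cnf}, we have $s^\circ\leq t^\circ$, and every member of $\args(s)$ is below $t$. There are three cases.
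\begin{itemize}
\item Let $s=\vartheta\alpha$. Then $t^\circ\geq\Omega+\Omega$, so $t=\vartheta\beta$ with $\alpha\leq\beta$. Since $\kappa(\alpha)<t$, we get $s\leq t$ from \eqref{eq:theta}.
\item If $t$ is an atom and $s$ is not, then $s<t$, because the exponents of $s$ are below $t$.
\item If neither is an atom, then $\Omega+s\leq\Omega+t$, so $s\leq t$.
\end{itemize}

By Proposition \ref{prop:coding}(2), the map $t\mapsto L_t$ turns a descending sequence in $T$ into a bad sequence of countable linear orders. So $\fra$ implies that $T$ is well-ordered. The atoms of $\vartheta_Z$ then form a well-order $Y$, since they embed into $T+1+Z$. The order $\vartheta_Z$ consists of the Cantor normal forms over these atoms, so it is isomorphic to $\varepsilon_Y$ and is well-ordered. The theorem follows from \cite{RV}.
\end{proof}

\begin{Corollary}
Fraïssé's conjecture is provable neither in $\atr$ nor in $\bi$.
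\end{Corollary}
\begin{proof}
The theory $\bi$ contains $\atr$, and by Theorem \ref{thm:fra}, $\fra$ implies its consistency over $\rca$. The claim follows from Gödel's second incompleteness theorem.
\end{proof}

\end{document}
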